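\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{observation}{Observation}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\sld}{\mathfrak{sl}_2}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\hn}{\widehat{\nabla}}
\newcommand{\ps}[1]{\langle #1\rangle}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Tr}{Tr}

\title[Lorentzian manifolds with a non-compact isometry group]{Killing fields and topology of compact Lorentzian manifolds with a non-compact isometry group}
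\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider compact Lorentzian manifolds $(M,g)$, of class $\mathcal C^\infty$ and of any dimension, whose isometry group is not compact. We prove that the universal cover always carries complete Killing fields, even when the isometry group of $M$ is discrete. We deduce that if $M$ is aspherical, then $\pi_1(M)$ has a non-trivial Abelian normal subgroup. In particular, every Lorentzian metric on a closed hyperbolic manifold has a compact isometry group. For smooth metrics, these facts were known in dimension $3$ by the work of Frances.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The isometry group of a compact Lorentzian manifold $(M,g)$ can be non-compact. Describing the manifolds for which this happens is a basic case of the program of D'Ambra and Gromov \cite{DG}. The Lie algebra of $\Isom(M,g)$ is understood \cite{Zi,AS,Z1}. However, the group may be infinite and discrete, and much less is known about $M$ itself.

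In dimension $3$, Frances obtained a complete classification \cite{F1}. It has two striking consequences: the universal cover $\tM$ always has continuous symmetries, and $M$ is never a hyperbolic manifold. This leads to two questions in higher dimension.
\begin{enumerate}
\item Does the non-compactness of $\Isom(M,g)$ produce Killing fields on $\tM$?
\item Can $M$ be a closed hyperbolic manifold, or more generally an aspherical manifold whose fundamental group has no non-trivial Abelian normal subgroup?
\end{enumerate}
For \emph{analytic} metrics, the first answer is positive by Gromov's theory \cite{Gr}, because local Killing fields extend to $\tM$. This extension property underlies \cite{DA,Z3,Me}. For smooth metrics, the theory only gives local Killing fields on a dense open set. The general global tool is Zeghib's approximately stable foliation \cite{Z2}, which is a priori only Lipschitz. More is known in the presence of a somewhere timelike Killing field \cite{PZ} or of a subgroup of exponential growth \cite{F2}. To our knowledge, both questions were open in dimension at least $4$, the second one even for analytic metrics. We answer them in this article.

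\subsection{Main results}

\begin{theorem}\label{thm:killing}
Let $(M,g)$ be a compact, time-oriented Lorentzian manifold whose isometry group is not compact. Then one of the following holds.
\begin{enumerate}
\item An isometry of $M$ uniformly contracts a smooth null line field $N^s$ and uniformly expands a smooth null line field $N^u$. On $\tM$ there is a Lie algebra of complete Killing fields, of dimension $3$ or $4$ and normalized by $\pi_1(M)$, whose values at each point contain $N^s\oplus N^u$.
\item All divergent sequences of isometries have the same approximately stable foliation. This foliation is smooth. Its lift to $\tM$ is orthogonal to a complete, nowhere vanishing, null Killing field, which $\pi_1(M)$ multiplies by constants.
\end{enumerate}
\end{theorem}

We do not claim a classification of the metrics in the second case. These Killing fields are nevertheless enough to constrain the topology.

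\begin{theorem}\label{thm:topology}
Under the same hypotheses, either $\pi_1(M)$ has an infinite Abelian normal subgroup, or it normalizes a non-trivial compact torus of isometries of $\tM$.
\end{theorem}

\begin{corollary}\label{cor}
Let $M$ be a closed aspherical manifold whose fundamental group has no non-trivial Abelian normal subgroup. Then every Lorentzian metric on $M$ has a compact isometry group.
\end{corollary}

This applies to closed manifolds of negative curvature and to closed locally symmetric spaces of non-compact type. In odd dimension, all of them carry Lorentzian metrics.

\subsection{Origin of the method}

We follow the scheme used by Pecastaing for conformal actions of rank $1$ simple groups \cite{P2}, which goes back to Zimmer \cite{Zi}. An invariant measure places algebraic elements ``virtually'' in the isotropy. The weights of a hyperbolic element then kill some components of the curvature, and unipotent elements of the isotropy constrain the other ones. Here no simple group acts on $M$. A virtual unipotent element nevertheless forces a part of the curvature to be invariant under some $\mathrm{SO}(1,d-1)$, $d\geq3$, and we use this rank $1$ group instead.

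Recurrence was already used to produce local isotropy in \cite{Gr,F1,F2}. The weight decomposition is standard for Kundt spacetimes \cite{CHPP}, and Lemma \ref{lem:fiber} is a formal version of the warped products of \cite{Z3}. The use of nilpotent hulls in Section \ref{ss:flat} is inspired by the work on parallel null flows in \cite{MZ,HKMZ}.

\subsection{Organization of the article}

Section \ref{s:background} collects general facts. Sections \ref{s:several} and \ref{s:one} establish the regularity statements in the two cases of Theorem \ref{thm:killing}, and construct the null Killing field. Section \ref{s:topology} constructs the remaining Killing fields and proves Theorem \ref{thm:topology}.

\subsection*{Conventions and notations}

Manifolds are connected and metrics are $\mathcal C^\infty$. We write $\ps{\,,}=g$, $\Gamma=\pi_1(M)$, $R(U,V)=[\nabla_U,\nabla_V]-\nabla_{[U,V]}$ and $(U\wedge V)Z=\ps{U,Z}V-\ps{V,Z}U$. The group $G$ of time-orientation preserving isometries of $M$ is assumed non-compact. We fix a smooth future unit timelike field $T$. It defines a Riemannian metric, to which the words ``bounded'' and ``short'' refer.

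\section{Background and general observations}\label{s:background}

\subsection{Limit fields}

The group $G$ acts properly on the frame bundle, so $f^*T$ tends uniformly to infinity when $f\to\infty$.

\begin{theorem*}[\cite{Z2}]
Every divergent sequence of $G$ has a subsequence $(f_k)$ whose approximately stable spaces form a Lipschitz field of degenerate hyperplanes $N^\perp$, tangent to a foliation $\F$ with totally geodesic leaves.
\end{theorem*}

The null line field $N$ is the limit of the most contracted directions, that is, of the lines spanned by $T_k=f_k^*T$. As $\nabla T_k$ is bounded for the metric defined by $T_k$, these line fields are uniformly Lipschitz, and the convergence is uniform. We call $N$ a \emph{limit field}. Two limit fields which agree at a point agree along its leaf.

A \emph{transversal} is a null geodesic $\gamma$ transverse to $\F$. The plaques are pieces of $\exp(N^\perp_{\gamma(\tau)})$. So, if $N\circ\gamma$ is differentiable at $\tau$ (resp. smooth near $\tau$), then $N$ is differentiable along (resp. smooth near) the whole leaf of $\gamma(\tau)$. In particular, $N$ is differentiable along almost every leaf.

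Along a leaf, $N$ is parallel. The bundle $S=N^\perp/N$, with its metric and connection, is locally pulled back from the Riemannian quotient $Q$ of the leaf by the $N$-lines. We denote by $\xi$ a section of $N$ which, unless otherwise stated, is parallel along the leafwise curves under consideration. We set $\theta=\ps{\xi,\cdot}$ and $\partial=\nabla_\xi$, and $v$ is the corresponding parameter on $N$-lines.

The letter $\eta$ always denotes a null vector with $\theta(\eta)=1$. These vectors form an affine space over $S$. Each of them identifies $S$ with the \emph{horizontal} space $\{\xi,\eta\}^\perp$. We encode $T$ by the vector $\eta$ of the plane spanned by $T$ and $\xi$, and by the \emph{height} $h=|\theta(T)|^{-1}$. This is the upper half-space model of the hyperbolic space of unit timelike vectors, with $N$ at infinity. For an isometry $f$, we denote by $(\eta+b,h')$ the coordinates of $f^*T$.

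\begin{observation}\label{obs:complete}
The leaves are geodesically complete. For every $\delta>0$ there is $C_\delta$ such that $h(v)\leq\delta|v|+C_\delta h(0)$ along all $N$-lines.
\end{observation}

\begin{proof}
Write the velocity of a leafwise curve as $V+s\xi$, with $V$ horizontal. In a parallel frame, $(\eta,h)$ has Euclidean speed $O(h|V|+|s|)$. The same holds for $T_k$, with $h'$ in place of $h$ and $s+\ps{b,V}$ in place of $s$. So the Euclidean distance $\Delta_k$ between $T$ and $T_k$ satisfies
\[|\dot\Delta_k|\leq C\big((\Delta_k+h)|V|+|s|\big),\]
with $C$ independent of $k$. The function $\Delta_k/h$ is bounded on $M$ for each $k$, and tends uniformly to infinity with $k$. Taking $V=0$ gives the second claim.

Along a geodesic, $|V|$ is constant and $\dot s=O(h+|s|)$. So $h$ and $s$ are bounded on bounded intervals. On such an interval, $\Delta_k$ stays away from $0$ if $k$ is large, hence so does $h$. The velocity is therefore bounded.
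\end{proof}

\begin{observation}\label{obs:life}
Let $X$ be a Killing field preserving $\F$, defined on a cover of a saturated open set. Its orbits have the same lifetime at all points of a leaf. If $X$ is tangent to $\F$, it is complete.
\end{observation}

Indeed, if $\psi^t$ is its local flow and $V\in N_x^\perp$, then $t\mapsto\exp(\psi^t_*V)$ is an orbit of $X$.

\subsection{Structure equations}

On a leaf along which $N$ is differentiable, define $w\in S$ by $\nabla_Z\xi\equiv-\theta(Z)w$ modulo $N$. It is constant along $N$-lines. If $Z$ is invariant under the linear holonomy of $\F$, then $\varphi=\theta(Z)$ satisfies $V\cdot\log\varphi=\ps{w,V}$. The volume of $M$ disintegrates along the leaves as $\varphi\,dv\,d\mathrm{vol}_Q$.

If $\eta$ is a field along a leaf, put $m=-\nabla_\xi\eta$ and $B(V)=-\nabla_V\eta$ for $V$ horizontal. The horizontal lift $V$ of a field of $Q$ satisfies $[\xi,V]=\ps{m,V}\xi$, so its flow stretches $dv$ at the rate $\ps{m,V}$. The definition of the curvature gives, in $S$,
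\begin{equation}\label{eq:riccati}
\nabla_Vw+\ps{w,V}w=R(\eta,V)\xi,\qquad \nabla_Vm+\ps{m,V}m=R(\xi,V)\eta+\partial B(V).
\end{equation}
A \emph{slope} of an arbitrary leaf $L$ is a limit, on the universal cover of $L$, of the fields $w$ of leaves converging to $L$. Since $N$ is Lipschitz, slopes exist by Ascoli's theorem. They are bounded and satisfy \eqref{eq:riccati}.

\subsection{Weights of the curvature}

Let $J=(R,\nabla R,\nabla^2R,\dots)$, and let $J^r$ be its truncation at order $r$. We grade tensors by giving $\xi$, $S$ and $\eta$ the weights $1$, $0$ and $-1$. As $J^r$ is bounded for the metrics defined by the $T_k$, it has no component of negative weight: $J=J_0+J_1+\cdots$. The component $J_0$ is a tensor on $N\oplus S\oplus N^*$ which does not depend on $\eta$.

Let $J_0(Z)$ be the contraction of $(\nabla J)_0$ with $Z$. In parallel frames, and for $V\in S$,
\begin{equation}\label{eq:J}
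\partial J_0=0,\quad \partial J_1=J_0(\xi),\quad\nabla_VJ_0=J_0(V),\quad J_0(\eta)=(w\wedge\eta)\cdot J_0 .
\end{equation}
The last identity is the transverse derivative of $J_{-1}=0$. It holds for every slope.

We call $\xi\wedge V$, $V\in S$, a \emph{null rotation}. Set
\[E=\{V\in S\mid(\xi\wedge V)\cdot J_0=0\},\qquad P=\R\xi\oplus E\oplus\R\eta,\qquad d=\dim P.\]
The function $d$ is upper semi-continuous. In a finite dimensional $\sld$-module, a vector of weight $0$ killed by the raising operator is invariant. Hence $\so(P)$ kills $J_0$.

Suppose $d\geq3$. This invariance and the first Bianchi identity show that $R_0(P,P)$ vanishes on $P^\perp$, and that $R_0$ has constant curvature $K$ on $P$. In particular $R(\xi,\eta)$ acts trivially on $S$. Equivalently, the leafwise curvature of $N$ vanishes, and $R(\eta,V)\xi=R(\xi,V)\eta$ in $S$. For $V\in E$, this vector is $-KV$.

\begin{lemma}\label{lem:fiber}
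Consider the open subset of a leaf where $d$ is minimal, and assume $d\geq3$. There is a vector $H\in S$, orthogonal to $E$ and determined by $J_0$, with the following properties, where $\kappa=-K-|H|^2$.
\begin{enumerate}
\item Along $E$, the tensor $J_0$ is parallel for $\hn_V=\nabla_V-H\wedge V$. Along $E^\perp$, the bundle $E$ is parallel for $\nabla$.
\item Every slope has the form $H+w_E$ with $w_E\in E$, and $\hn_Vw_E+\ps{w_E,V}w_E=\kappa V$ for $V\in E$.
\item We have $|w_E|^2\leq\kappa$. In particular $\kappa\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:J}, the component $H$ of a slope orthogonal to $E$ is determined by $J_0$. The map $Z\mapsto J_0(Z)-(H\wedge Z)\cdot J_0$ is $\so(P)$-equivariant on $P$ and vanishes at $\eta$. By irreducibility,
\begin{equation}\label{eq:H}
J_0(Z)=(H\wedge Z)\cdot J_0\quad\text{for all }Z\in P.
\end{equation}
For $V\perp P$, the tensor $J_0(V)$ is $\so(P)$-invariant. Differentiating the equation of $E$ along $V$ then shows that $E$ is parallel. This proves (1).

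It follows that $E$, $H$ and $\kappa$ are $\hn$-parallel along $E$, and (2) is a rewriting of \eqref{eq:riccati}. The $\hn$-geodesics tangent to $E$ are defined for all time, because $J_0$, hence $d$, does not change along them. On such a geodesic, with unit velocity $V$, the bounded function $u=\ps{w_E,V}$ satisfies $\dot u=\kappa-u^2$. This gives (3).
\end{proof}

The integral manifolds of $N+E$ in this open set will be called \emph{horizons}.

\subsection{Killing generators}\label{ss:generators}

Following Kostant \cite{Ko}, Killing fields $X$ are identified, via their jets $(X,\nabla X)$, with the parallel sections of $TM\oplus\so(TM)$ for the connection
\[\nabla_Z(V,A)=(\nabla_ZV-AZ,\ \nabla_ZA-R(Z,V)).\]
Consider a family of tensors which contains $R$ and is stable under $\nabla$. A \emph{generator} is a pair $(V,A)$ such that $\nabla_V\psi=A\cdot\psi$ for all $\psi$ in the family. The curvature of the connection vanishes on generators, and the derivatives of a smooth field of generators are generators \cite{No}.

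We also use Lie's theorem. Near each point of a dense open set, a finite dimensional Lie algebra of vector fields on an interval is either zero or transitive. In the second case it is conjugate into the projective algebra $\sld$, so an element vanishing at order $3$ is zero.

\section{Groups with several limit fields}\label{s:several}

We assume here that the open invariant set $W$, formed by the points where two limit fields differ, is not empty.

\begin{proposition}\label{prop:hyperbolic}
Some $f\in G$ uniformly contracts a smooth limit field $N^s$ and uniformly expands a smooth limit field $N^u$.
\end{proposition}

\subsection{A compact invariant subset}

If $N_x\neq N'_x$, choose $\eta\in N'$. Then $J=J_0$ at $x$. If $J$ has no negative weight with respect to a third null line, it is fixed by the null rotation taking $N'$ to this line, which must then lie in $P$. So $P$ depends only on $J$, and contains all the limit fields.

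Let $O\subset W$ be the open set where $d$ is minimal. A leaf on which two limit fields differ is contained in $W$, so Lemma \ref{lem:fiber} applies on $O$ when $d\geq3$. If moreover $\kappa$ is not identically zero on $O$, we replace $O$ by $O\cap\{\kappa>0\}$. Fix $x_0\in O$ and a large $r$, and let
\[\mathcal C=\{x\in W\mid J^r(x)\text{ is isometric to }J^r(x_0)\}\subset O.\]

\begin{lemma}\label{lem:compact}
The set where two given limit fields agree is open and closed in $O$. The set $\mathcal C$ is compact, and is a union of $N$-lines for every limit field $N$.
\end{lemma}

\begin{proof}
If $d=2$, each limit field is one of the two null lines of the continuous plane field $P$. If $d\geq3$, we claim that all limit fields are locally parallel for a common continuous connection. The first assertion follows in both cases.

Let $Z_P$ denote the projection of $Z$ on $P$, and put $\hn_Z=\nabla_Z-H\wedge Z_P$. If $\kappa=0$, then $w=H$, so every limit field is $\hn$-parallel.

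If $\kappa>0$, work on $O\cap\{N\neq N'\}$ with $\eta\in N'$. Then $m$ is the slope $w'$ of $N'$. The horizontal field $w_E$ is defined on almost every leaf of $\F$. It is bounded and tangent to $\F\cap\F'$, whose leaves are complete Riemannian manifolds by Observation \ref{obs:complete}. So its flow is complete, and it preserves our open set. By Lemma \ref{lem:fiber}, its divergence for the volume of $M$ is
\[(d-2)\kappa+\ps{w_E,w'_E}\geq(d-3)\kappa\geq0 .\]
As the volume is finite, the divergence vanishes almost everywhere. Thus $d=3$ and $w_E=-w_E'=\pm\sqrt\kappa\,e$, where $e$ is a local unit section of $E$. The sign is constant along almost all plaques of both foliations, hence is locally constant. This means that $N$ and $N'$ are parallel for the same one of the two connections $\hn_Z\pm\sqrt\kappa\,Z_P\times{}$, where $\times$ is the cross product of $P$. A third limit field differs locally from $N$ or from $N'$, so the claim is proved.

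Let $x_i\in\mathcal C$ converge to $y$. Then $J_0^r(y)$ is isometric to $J^r(x_0)$, so the points of $W$ near $y$ lie in $O$. Once a limit field is fixed, $E$, $H$ and the class of $\eta\in P$ modulo $E$ are solutions of linear systems of constant rank, the last one being $J_1^r=0$. So $P$, $H$ and $\kappa$ extend continuously to $\overline W$ near $y$. By the above, two limit fields distinct at $x_i$ remain distinct along a short segment from $x_i$ to $y$. Hence $y\in\mathcal C$. The last assertion follows from $\partial J_0=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:hyperbolic}}

Replace $O$ by the component of $x_0$, $\mathcal C$ by its trace on this component, and $G$ by its stabilizer. The latter has finite index since the volume is finite, so it has the same limit fields. Two limit fields are now either equal or everywhere distinct on $O$.

Take sequences $(f_k)$ and $(f'_k)$ whose limit fields are distinct on $O$, and such that their inverses also have limit fields. If $(f_k)$ and $(f_k^{-1})$ have distinct limit fields on $O$, set $f=f_k$ with $k$ large. Do likewise with $(f'_k)$. In the remaining case, set $f=f_kf'_k$. In all cases, $f^*T$ and $f_*T$ are arbitrarily close to two null line fields which are distinct on $\mathcal C$. By the cone criterion, over $\mathcal C$, $f$ exponentially contracts an invariant null line field and expands another one.

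Let $N^s$ and $N^u$ be limit fields of subsequences of $(f^j)$ and $(f^{-j})$. They are $f$-invariant and extend these two line fields. Let $\F^s$, $\F^u$ be their foliations, and $W_f=\{N^s\neq N^u\}$. For $y\in W_f$, let $\delta(y)\in[0,\infty]$ be the distance from $y$ to $\mathcal C$ in its leaf of $\F^s\cap\F^u$. This function is $f$-invariant. By completeness, the sets $\{\delta\leq c\}$ are compact.

Consider two geodesics of a leaf of $\F^s$ which start on the same $N^s$-line with the same velocity in $S$. They remain on common $N^s$-lines, because Jacobi fields with initial data in $N^s$ stay in $N^s$. So, in $W_f$, a broken geodesic of a leaf of $\F^s$ joining $y$ to $\mathcal C$ can be replaced by one tangent to $\F^s\cap\F^u$, of the same length. Hence $W_0=\{\delta<\infty\}$ is the saturation of $\mathcal C$ by $\F^s$, and likewise by $\F^u$. It is therefore open and closed in $W_f$. Moreover $\delta$ is upper semi-continuous, since $\mathcal C$ is a union of $N^u$-lines.

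Parallel transport along $\F^s\cap\F^u$ preserves $N^s$ and $N^u$. So there is $\chi>0$ such that every $f$-invariant probability measure with compact support in $W_0$ satisfies
\[\int\log\|Tf|_{N^s}\|\leq-\chi,\qquad\int\log\|Tf|_{N^u}\|\geq\chi .\]
Suppose that $\delta$ is unbounded on $W_0$. Take invariant measures on the orbit closures of points $y_i$ with $\delta(y_i)\to\infty$. A limit measure satisfies both inequalities and is supported on $\partial W_0$. This is absurd, since $N^s=N^u$ there. So $W_0$ is compact and open. Thus $W_0=M$, and the contraction and expansion are uniform.

It remains to prove smoothness, for which we use Hopf's argument. The slope $w$ of $N^s$ is a measurable invariant section of $(N^s\oplus N^u)^\perp$, on which $f$ acts isometrically. Two points of an $N^u$-line are backward asymptotic. If both backward orbits spend more than half of their time in a Lusin set of $w$, their values of $w$ correspond under parallel transport modulo $N^u$. So $w$ is parallel modulo $N^u$ along almost every $N^u$-geodesic $\gamma$. Normalize $\xi\in N^s$ by $\theta(\dot\gamma)=1$. Then $\dot\xi=-w$, so $\xi$ is smooth along $\gamma$. These transversals meet every leaf, hence $N^s$ is smooth. The same holds for $N^u$. \qed

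\section{Groups with a single limit field}\label{s:one}

We now assume that $G$ has only one limit field $N$, and we prove the second case of Theorem \ref{thm:killing}. The field $N$ is $G$-invariant. Since both $f^*T$ and $f_*T$ tend to it,
\begin{equation}\label{eq:b}
|b|/(h+h')\to\infty\quad\text{uniformly on $M$ as }f\to\infty .
\end{equation}
Let $U$ be the open, saturated, invariant set on which $N$ is smooth.

\subsection{Virtual isotropy}

\begin{proposition}\label{prop:virtual}
At every point of $M$, a non-zero null rotation kills $J$. In particular $d\geq3$. At every point of $U$, a non-zero null rotation fixes all the jets of $(g,N)$ in normal coordinates.
\end{proposition}

\begin{proof}
The condition is closed, so it is enough to treat a fixed order $r$ and almost every point. The stabilizer of a null line is the similarity group of $S$. It acts algebraically on the space of $r$-jets, hence with locally closed orbits. So there is a measurable frame field adapted to $N$ in which the differential at $x$ of any $f\in G$ lies in the stabilizer of the $r$-jet at $x$.

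The volume is invariant and finite. By Poincar\'e recurrence, almost every $x$ returns, under a divergent sequence of $G$, to a set where this frame field is bounded. The stabilizer therefore contains a sequence satisfying \eqref{eq:b}. But an algebraic group of similarities without translations fixes a point, and then contains no such sequence.
\end{proof}

\subsection{The Killing field on the smooth locus}\label{ss:smooth}

On $U$, put $j=(\xi,w\wedge\xi)$. By \eqref{eq:riccati}, $\nabla_Vj=-\ps{w,V}j$ for $V\in N^\perp$. Along a transversal $\gamma$, we take $\eta=\dot\gamma$ and normalize $\xi$ accordingly. Then $\dot\xi=-w$ and $\nabla_\eta j=(0,\Phi)$, where $\Phi=\dot w\wedge\xi-R(\eta,\xi)$. A Killing field $X$ preserving $N$ induces the vector field $\theta(X)\partial_\tau$ on $\gamma$, viewed as a local leaf space.

Suppose that $X_\tau$ is a smooth family of Killing fields, with jet $(0,\xi\wedge e(\tau))$ at $\gamma(\tau)$, where $e(\tau)$ is horizontal. Let $X'_\tau$ be its derivative with respect to $\tau$. Then the jets at $\gamma(\tau)$ are
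\begin{equation}\label{eq:bracket}
X'_\tau:\ (-e,\,-w\wedge e+\xi\wedge\dot e),\qquad[X'_\tau,X_\tau]:\ |e|^2j+2\ps{w,e}(0,\xi\wedge e).
\end{equation}

\begin{lemma}\label{lem:killing}
On $U$, the line $N$ is locally spanned by a Killing field. In particular $\xi$ is a Jacobi field along transversals contained in $U$.
\end{lemma}

\begin{proof}
We show that the line $\R j$ is parallel and flat. It is enough to do so on a dense set. By Gromov's integrability theorem \cite{Gr} (see also \cite{P1}), there is a dense open subset of $U$ on which the algebra $\kk$ of local Killing fields of $(g,N)$ is locally constant, and on which every infinitesimal isometry of high enough order comes from $\kk$. By Proposition \ref{prop:virtual}, after shrinking $\gamma$, we get a family $X_\tau\in\kk$ as above with $e\neq0$. By \eqref{eq:bracket}, $j$ is the jet at $\gamma(\tau)$ of some $Z_\tau\in\kk$. The field $Z'_\tau$ has jet $(0,\Phi)$.

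The endomorphism $\Phi$ preserves $N$ and acts trivially on $S$. The flow of $X_\tau$ fixes it, since $\nabla j\equiv\theta\otimes(0,\Phi)$ modulo $j$. So $\Phi$ is a null rotation $\xi\wedge\psi$. It follows that $\theta(Z_\tau)$ vanishes at order $3$ at $\gamma(\tau)$. By Lie's theorem, after shrinking $\gamma$, all the $Z_\tau$ lie in the ideal $\kk_0$ of fields tangent to $\F$. So does $Z'_\tau$, which forces $\ps{w,\psi}=0$. Applying \eqref{eq:bracket} to the family $Z'_\tau$, we obtain
\[[Z''_\tau,Z'_\tau]=|\psi|^2Z_\tau .\]
The elements of $\kk_0$ whose jets have weight $1$ along a given plaque form an Abelian ideal of $\kk_0$, and each $Z_\tau$ belongs to such an ideal. So the span $\mathfrak z$ of the $Z_\tau$ lies in the nilradical of $\kk_0$. If $\psi\neq0$ on an interval, then restricting to it gives $\mathfrak z\subset[\mathfrak z,\mathfrak z]$, which is impossible. Thus $\Phi=0$.
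\end{proof}

\subsection{Frames along horizons}

Let $\Y$ be a saturated invariant set and let $x_0\in\Y$ minimize $d$ on $\Y$. Let $\X$ be the set of points of $\Y$ where $J_0^r$ is, up to isometry, close to $J_0^r(x_0)$, with $r$ large. It is invariant, open in $\Y$, and is a union of horizons. The objects of Lemma \ref{lem:fiber} are uniformly bounded on $\X$, together with their leafwise derivatives.

Translating $\eta$ by $V$ changes $J_1$ by $-(\xi\wedge V)\cdot J_0$. So the condition $J^r_1\perp(\xi\wedge S)\cdot J_0^r$ determines $\eta$ modulo $E$. A field $\eta$ on $\X$ is \emph{adapted} if it satisfies this condition and is bounded together with its leafwise derivatives. By \eqref{eq:J} and \eqref{eq:H}, an adapted field has $m=H+m_E$ with $m_E\in E$.

For $f\in G$, the field $\eta'=f^*\eta$ satisfies the same orthogonality condition. So $b=\eta'-\eta$ lies in $E$, and \eqref{eq:b} still holds. The $\eta'$-horizontal lift of $V$ is $V-\ps{b,V}\xi$. Hence, with constants independent of $f$,
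\begin{align}
&\partial b=m-m',\qquad\nabla_Vb=-\ps{b,V}m'+O\big((h+h')|V|\big)&&(V\in S),\label{eq:db}\\
&\hn_Vm_E+\ps{m_E,V}m_E=\kappa V+\partial B_E(V)&&(V\in E).\label{eq:dm}
\end{align}
Consider an $N$-segment of length $\ell=\int dv$, with heights $h_0,h_1$ at its ends, and put $D=\int m_E\,dv$. Move it horizontally along a $\hn$-geodesic with unit velocity $V\in E$. By \eqref{eq:dm},
\begin{equation}\label{eq:segment}
\dot\ell=\ps{D,V},\qquad\dot D=\kappa\ell V+O(h_0+h_1).
\end{equation}

\begin{lemma}\label{lem:good}
For every $\epsilon>0$ there is an adapted field with $|m_E|\leq\sqrt\kappa+\epsilon$.
\end{lemma}

\begin{proof}
In \eqref{eq:segment}, $\ell$ remains positive and the heights grow at most exponentially. Moving in the direction of $-D$, we see that $|D|\leq(\sqrt\kappa+\epsilon/2)\ell$ whenever $\ell/(h_0+h_1)$ is large enough.

Set $\lambda=\delta|b|$, with $\delta$ small and then $f$ large. We have $\partial\lambda=O(\delta)$, and $h/\lambda$ is small on $[v-\lambda,v+\lambda]$. Replace $\eta(v)$ by its barycenter over this window, computed in a parallel frame. The new field is adapted, and its $m_E$ equals $D/\ell+O(\delta)$, where $D$ and $\ell$ refer to the window.
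\end{proof}

For such a field and $f$ large, \eqref{eq:db} shows that the leafwise derivative of $\log|b|$ is at most $\sqrt\kappa+2\epsilon$ on horizontal unit vectors, and is small on bounded vectors of $N$. Letting $\epsilon\to0$, we get

\begin{observation}\label{obs:holonomy}
If $\kappa=0$ on $\X$, parallel transport along leafwise loops of $\X$ acts trivially on $N$.
\end{observation}

\subsection{Horizons with $\kappa>0$}

Since $d\geq3$ everywhere, the set $\A=\{d=3,\ \kappa>0\}$ is open.

\begin{proposition}\label{prop:ads3}
We have $\A\subset U$, and $w=H+\sqrt\kappa\,e$ on $\A$ for a unit section $e$ of $E$. On a set $\X\subset\A$, there are adapted fields with $\ps{m,e}\leq\epsilon$.
\end{proposition}

\begin{proof}
Take $\Y=M$ and $x_0\in\A$. Let $e$ be a unit section of $E$, on a double cover if necessary, and identify $E$ with $\R$. As $\kappa$ is constant along horizons, we may rescale the time of the horizontal flow of $e$ and compute as if $\kappa=1$. Fix $f$ large. For an $N$-segment, set $\alpha=\int|b|\,dv$. By \eqref{eq:db}, along the flow,
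\[\dot\alpha=\int|b|(m_E-m'_E)\,dv+o(\alpha)=\pm\tfrac12\big[b^2\big]+o(\alpha),\]
where the bracket is taken between the two ends and $o$ refers to $f\to\infty$.

Say that a segment is \emph{expanding} if $D>-\ell/10$ and $\alpha<\epsilon_0\ell^2$. Shorten such a segment by at most $\delta\ell$ on each side, so that $|b|\leq\alpha/(\delta\ell)$ at the new ends. The heights at these ends are even smaller. Now flow for time $1$. Choose $\delta$ small, and then $\epsilon_0$ much smaller than $\delta^2$. By \eqref{eq:segment}, the image has length at least $1.3\,\ell$ and has $D>0$. Meanwhile $\alpha$ is multiplied by at most $1.1$. So the image is expanding again. By induction, the length of an expanding segment tends to infinity under the flow.

By Observation \ref{obs:complete}, every segment with $\ell/h_0$ large is expanding for a suitable sign of $e$. Being expanding is an open condition, so such segments fill a neighborhood of the given one. At time $t$, the volume of the image of this neighborhood is comparable to the integral, over the family of segments, of
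\[(\cosh t+w_E\sinh t)\,\ell(t),\]
the first factor being the growth of $\varphi$. This volume is bounded and $|w_E|\leq1$. So $w_E=-1$ almost everywhere in the neighborhood.

Thus the derivative of $N$ is locally a smooth function of $(x,N_x)$, and $N$ is smooth. If $e$ is now oriented like $w_E$, we have shown that all long segments have $D<0$. The averaging of Lemma \ref{lem:good} gives the last claim.
\end{proof}

\begin{proposition}\label{prop:ads4}
Let $\Y$ be a saturated invariant set, open or closed. At a point $x_0$ minimizing $d$ on $\Y$, either $\kappa=0$ or $d=3$.
\end{proposition}

\begin{proof}
Assume $d\geq4$ and $\kappa(x_0)>0$. We may assume $\kappa$ bounded below on $\X$. Take $\eta$ as in Lemma \ref{lem:good}, and let
\[Y=m_E-\Tr(B_E|_E)\,\xi .\]
This field is bounded and tangent to the horizons, so it is complete. By \eqref{eq:dm} and Lemma \ref{lem:fiber}(1), its divergence for $dv\,d\mathrm{vol}_Q$ is $(d-2)\kappa\geq2\kappa$. We will find a non-zero finite measure, on a $Y$-invariant set, for which the divergence is still positive. This is a contradiction.

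If $x_0$ is interior to $\Y$, we take the volume of $M$. Indeed, $Y\cdot\log\varphi=\ps{w_E,m_E}\geq-\kappa-O(\epsilon)$.

Otherwise $\Y$ is closed, and some leaf $L$ meeting $\X$ is isolated in $\Y$ on one side. For $x\in L$, let $t(x)$ be the time needed by the orbit of $\pm T$ to come back to $\Y$ on this side, truncated at a small constant $t_0$. Put $\sigma=t/h$. These pieces of orbits are disjoint, so $\sigma\,dv\,d\mathrm{vol}_Q$ has finite mass on $L$. We take the smaller density
\[\varrho=\min(\sigma,1/|b|)\]
on $L\cap\X$, with $f$ large.

Where $\varrho=1/|b|$, \eqref{eq:db} gives $Y\cdot\log\varrho\geq-\kappa-O(\epsilon)$. Where $\varrho=\sigma$, the time $t\leq h/|b|$ is small and measures the distance between two plaques. So $Y\cdot\log\sigma$ is, up to $O(t)$, an average of $\ps{w,m_E}$ over the leaves in between. As $t\to0$, the values of $w$ on these leaves accumulate on slopes at points of $\overline\X\subset\Y$. Lemma \ref{lem:fiber}(3) then gives the same lower bound. The divergence is thus at least $\kappa-O(\epsilon)>0$.
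\end{proof}

\subsection{Smoothness of the limit field}

Suppose that $\Sigma=M\setminus U$ is not empty. By Propositions \ref{prop:ads3} and \ref{prop:ads4}, $\kappa=0$ on the relatively open subset of $\Sigma$ where $d$ is minimal. There, every slope equals $H$.

Take a short transversal $\gamma$ through this subset, and identify $\Sigma$ with its trace on $\gamma$. On $\Sigma$, the vector $H$ solves a linear system of constant rank. So it extends to a smooth function $H(\tau,\xi)$ of $\tau$ and of the null vector $\xi$. If $\Sigma$ contained an interval, $\xi$ would satisfy $\dot\xi=-H(\tau,\xi)$ on it and would be smooth. So $\Sigma$ is nowhere dense.

Let $\delta=\dot\xi+H(\tau,\xi)$. It vanishes almost everywhere on $\Sigma$. On the gaps of $\Sigma$, the field $\xi$ is Jacobi by Lemma \ref{lem:killing}, so $\delta$ is uniformly Lipschitz there. It tends to $0$ at the ends of gaps which lie in $\Sigma$, since limits of $w$ are slopes. Hence $\delta$ is Lipschitz and $\xi$ is $\mathcal C^{1,1}$. The field
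\[\psi=R(\xi,\eta)\eta-\tfrac{D}{d\tau}H(\tau,\xi)\]
is then continuous, and $\ddot\xi+R(\xi,\eta)\eta=\psi+\dot\delta$. So $\psi$ has zero integral over each gap with both ends in $\Sigma$. Small gaps accumulate at every non-isolated point of $\Sigma$, so $\psi$ vanishes at these points. As $\dot\delta=0$ almost everywhere on $\Sigma$, the Jacobi equation holds almost everywhere on $\gamma$. Thus $\xi$ is smooth, a contradiction.

So $U=M$. By Lemma \ref{lem:killing}, the lift of $N$ to $\tM$ is spanned by a Killing field, unique up to a constant. It is complete by Observation \ref{obs:life}. This proves the second case of Theorem \ref{thm:killing}.

\section{Killing algebras and the fundamental group}\label{s:topology}

\subsection{A criterion}

We use a theorem of Auslander (\cite{Ra}, Theorem 8.24): if a discrete subgroup $\Gamma$ of a Lie group normalizes a closed connected solvable subgroup $\mathbf A$, then $(\overline{\Gamma\mathbf A})^0$ is solvable.

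\begin{lemma}\label{lem:criterion}
Let $\mathbf A\subset\Isom(\tM)$ be a connected solvable subgroup normalized by $\Gamma$. Let $z$ be an isometry, possibly trivial, commuting with $\mathbf A$ and $\Gamma$. Assume that $\gamma_ka_kz^{n_k}$ is bounded for some $a_k\in\mathbf A$, $n_k\in\Z$ and pairwise distinct $\gamma_k\in\Gamma$. Then $\Gamma$ has an infinite, finitely generated, Abelian normal subgroup.
\end{lemma}

\begin{proof}
Let $\mathbf H$ be the closed group generated by $\Gamma$, $\mathbf A$ and $z$. Embed it in $(\mathbf H\times\R)/\langle(z,-1)\rangle$, and replace $\mathbf A$ by the closure of the image of $\mathbf A\times\R$, which contains $z$. The intersection of $\Gamma$ with $(\overline{\Gamma\mathbf A})^0$ is normal in $\Gamma$. It contains infinitely many $\gamma_k^{-1}\gamma_l$. Being discrete in a connected solvable Lie group, it is polycyclic. It therefore has an infinite Abelian characteristic subgroup.
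\end{proof}

Say that a group $\mathbf B$ acting isometrically on $\tM$ is \emph{recurrent} if the product map $\Gamma\times\mathbf B\to\Isom(\tM)$ is not proper. A one-parameter subgroup of a Lie group is either properly embedded or dense in a torus. So, by Lemma \ref{lem:criterion}, Theorem \ref{thm:topology} holds in each of the following situations.
\begin{itemize}
\item[(R1)] $\Gamma$ normalizes a non-trivial recurrent flow.
\item[(R2)] $\Gamma$ normalizes an algebra $\sld\oplus\R$ of complete Killing fields, and there is an equivariant map from $\tM$ to $\R P^1$. The generator $z$ of the center of $\widetilde{\mathrm{SL}}_2$ commutes with $\Gamma$, and $\langle z\rangle\times\R$ is recurrent.
\end{itemize}
In (R2), $z$ translates the lifted map $\tM\to\R$ and the flow preserves it. So $z^{n_k}a_k\to\infty$ whenever $|n_k|\to\infty$.

\subsection{The case of several limit fields}

Let $f$, $N^s$, $N^u$ be as in Proposition \ref{prop:hyperbolic}. Take local sections $\xi\in N^s$ and $\eta\in N^u$. The tensor $\xi\wedge\eta$ is globally defined. This tensor, $R$, and all their derivatives are $f$-invariant and bounded, so they have weight $0$. Hence $\beta=(0,\xi\wedge\eta)$ is a field of generators for this family. It is parallel along $S$. Put
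\[k_+=\nabla_\xi\beta,\qquad k_-=\nabla_\eta\beta,\qquad k_0=\nabla_\eta k_+ .\]
The vector parts of $k_+$ and $k_-$ are $\xi$ and $-\eta$.

Modulo $k_\pm$, we have $\nabla_\xi k_+\equiv\nabla_\eta k_-\equiv0$, because $f$-invariant bounded tensors have weight $0$. Since the curvature vanishes on $\beta$, we also have $\nabla_Vk_\pm\equiv0$ for $V\in S$, and $\nabla_\xi k_-\equiv k_0$. Since it vanishes on $k_\pm$, all derivatives of $k_0$ are combinations of $k_\pm$ and $k_0$. So $\beta,k_\pm,k_0$ span a parallel flat subbundle, of rank $3$ or $4$.

Its parallel sections form a space $\s$ of Killing fields of $\tM$ preserving $N^s$ and $N^u$. This space is invariant under local isometries preserving $N^s$ and $N^u$, so it is a Lie algebra normalized by $\Gamma$. By Observation \ref{obs:life}, applied to both foliations, its elements have constant lifetime and are complete. This ends the proof of Theorem \ref{thm:killing}.

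Fix $x\in\tM$ and view $\beta(x)$ and $k_\pm(x)$ as elements of $\s$. The $k_\pm$ are eigenvectors of $\mathrm{ad}\,\beta$ with non-zero real eigenvalues. So $\s$ is solvable, or isomorphic to $\sld$ or $\sld\oplus\R$.

\emph{If $\s$ is solvable}, choose $\gamma_i\in\Gamma$ bringing $\exp(ik_+)x$ into a fixed compact set. As $\exp(t\beta)$ realizes all boosts at $x$, there are $t_i$ such that $\gamma_i\exp(ik_+)\exp(t_i\beta)$ is bounded. The adjoint action of $\exp(ik_+)\exp(t_i\beta)$ on $\beta$ is unbounded. So there are infinitely many distinct $\gamma_i$, and Lemma \ref{lem:criterion} applies.

\emph{If $\s=\sld$}, the orbits are surfaces tangent to $N^s\oplus N^u$, with nowhere vanishing Gauss curvature. They form a Riemannian foliation, since $S$ is totally geodesic. Their curvature form is leafwise exact, because $N^s$ is a trivial bundle. By Stokes' formula, the Gauss curvature has zero integral over $M$, which is absurd.

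\emph{If $\s=\sld\oplus\R$}, the central component of $\beta(x)$ does not depend on $x$, since $k_\pm\in[\s,\s]$. It is non-zero, since the $\beta(x)$ span $\s$. So $\Gamma$ commutes with the central flow. The map $x\mapsto\R k_+(x)$ takes values in the circle of nilpotent lines of $\sld$. The group $\Gamma$ preserves the time orientation, hence the two halves of the nilpotent cone, so it commutes with $z$.

Thus $\langle z\rangle\times\R$ acts on $M$ and preserves $N^s$ and $N^u$. On a ball of radius $r$ of a lattice $\Z^2$ of this group, the logarithm of the dilation of $N^s_x$ is $O(r)$. By the pigeonhole principle, there are elements far from each other with nearly the same dilation. So the group is recurrent, and (R2) holds.

\subsection{Null rotations along the leaves}

From now on there is a single limit field. We denote by $\xi$ the Killing field of $\tM$, by $j$ its jet, and by $\phi^s$ its flow. Along a leaf, $(0,\xi\wedge\beta)$ is parallel modulo $j$ exactly when the section $\beta$ of $S$ satisfies
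\begin{equation}\label{eq:transport}
\nabla_V\beta=-\ps{w,V}\beta-\ps{\beta,V}w .
\end{equation}
Let $\I_x\subset E_x$ be the space of vectors whose transport by \eqref{eq:transport}, along every leafwise path, satisfies $(\xi\wedge\beta)\cdot J=0$. The union of the $\I_x$ is closed.

The Jacobi equation of $\xi$ gives $|w|^2=-K$. So, by \eqref{eq:riccati}, a solution of \eqref{eq:transport} with values in $\I$ satisfies $V\cdot\ps{w,\beta}=-2\ps{w,V}\ps{w,\beta}$.\begin{lemma}\label{lem:nonlocal}
For every $x\in\tM$ there is $C_x$ with the following property. For every isometry $a$ of $\tM$ preserving $N$ with $h'(x)<2h(x)$, the vector $b(x)$ lies at distance at most $C_x$ from $\I_x$. Moreover $\I_x\neq0$.
\end{lemma}

\begin{proof}
Let $c$ be a horizontal path starting at $x$. Choose $s(t)$ such that $t\mapsto a\phi^{s(t)}c(t)$ is horizontal, and let $(\eta+b_t,h'_t)$ be the coordinates of $(a\phi^{s(t)})^*T$ at $c(t)$. Then $\dot s=-\ps{b_t,\dot c}$, and $h'_t$ stays bounded. Since $\nabla\xi=w\wedge\xi$, the vector $b_t$ satisfies \eqref{eq:transport} up to a bounded error.

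At the end of $c$, the tensor $J^r$ is bounded in the frame $(\eta+b_1,h'_1)$. Its weights are non-negative, so $\exp(-\xi\wedge b_1)\cdot J^r$ is bounded. Orbits of unipotent groups are closed, hence $\xi\wedge b_1$ is at bounded distance from the stabilizer of $J^r$. Finitely many paths and a finite order suffice to define $\I_x$. The first claim follows.

The set $\{\I=0\}\subset M$ is open and invariant. For $f\in G$, either $f$ or $f^{-1}$ satisfies $h'<2h$ on half of its volume. If this set were not empty, one of its points would satisfy $h'<2h$ for a divergent sequence. This contradicts \eqref{eq:b} and the first claim.
\end{proof}

Consider the generators for $R$, $\xi$ and their derivatives which remain generators under parallel transport along all leafwise paths. They include $j$ and the pairs $(0,\xi\wedge\beta)$, $\beta\in\I$. Their dimension is upper semi-continuous. So they form a smooth subbundle on a dense saturated open set, which we call \emph{generic}. By Section \ref{ss:generators}, this subbundle is parallel and flat. It defines a local Killing algebra $\kk$ commuting with $\xi$.

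We shrink the generic set so that $\dim\I$ is locally constant, the ideal $\kk_0$ of fields tangent to $\F$ is locally constant, and Lie's theorem applies. Along a transversal, a section $e(\tau)$ of $\I$ then gives a family $X_\tau\in\kk$ as in \eqref{eq:bracket}. The function $\theta(X_\tau)$ has $2$-jet $(0,0,-2\ps{w,e})$ at $\tau$. The fields with jet in $\R j\oplus(0,\xi\wedge\I)$ along a plaque form an Abelian algebra $\mathfrak v_\tau$, normalized by $\kk_0$.

\subsection{The case $\A\neq\emptyset$}

Let $\mathcal S$ be the saturation of $\A$. On $\mathcal S$, the space $\I$ is a smooth line bundle, nowhere orthogonal to $w$.

\begin{lemma}
We have $\mathcal S=M$. The fields $\xi$ and $X_\tau$ span an algebra $\s\simeq\sld\oplus\R\xi$ of complete Killing fields of $\tM$.
\end{lemma}

\begin{proof}
\emph{The algebra.} On the generic part of $\mathcal S$, let $\s$ be generated by $\xi$ and the $X_\tau$. Its image on a transversal is $\sld$, because it contains a field with a double zero. Also $[X_\tau,\kk_0]\subset\mathfrak v_\tau\cap\kk_0=\R\xi$. So $\s/\R\xi$ is a central extension of $\sld$. It is perfect by \eqref{eq:bracket}, hence equal to $\sld$.

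The jets of $\s$ are spanned by $j$, by $(0,\xi\wedge e)$, and by the first two transverse derivatives of the latter. These four sections are smooth and independent on all of $\mathcal S$. By continuity, they span a parallel flat subbundle there.

\emph{The set $\mathcal S$.} Suppose that a transversal lies in $\mathcal S$ for $\tau<1$. The jets of the fields $X\in\s$ extend to $\tau=1$ by parallel transport. The functions $\theta(X)$ define a projective algebra on the transversal, so their Wronskian is a non-zero constant. Therefore the class in $\s/\R\xi$ with $2$-jet $(0,0,1)$ at $\tau$ stays bounded as $\tau\to1$.

In the limit we get $\beta\in\I$ with $\ps{w,\beta}\neq0$ at $\gamma(1)$, hence along its whole leaf $L$. So $\kappa>0$ at the points minimizing $d$ on $L$. Proposition \ref{prop:ads4}, applied to $\overline{G\cdot L}$, shows that these points lie in $\A$. Thus $\mathcal S$ has no boundary leaf, and $\mathcal S=M$.

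\emph{Completeness.} Let $X\in\s$. Its lifetime is unchanged by adding a multiple of $\xi$. By Observation \ref{obs:life}, it is enough to find, on every leaf where $y=\theta(X)\neq0$, a point where the jet of $X$ modulo $j$ is uniformly bounded.

By compactness, finitely many sets $\X\subset\A$ meet all the leaves. Work on a horizon of one of them, with $e$ and $\eta$ given by Proposition \ref{prop:ads3} and $f$ large. Put $p=\ps{X,w}$. The derivative of $y$ along the transversal with velocity $\eta$ is $-2p$. We have
\[\xi\cdot p=\ps{m-w,w}\,y,\qquad\ps{m-w,w}\leq-\kappa/2 .\]
So $p$ has exactly one zero on each $N$-line. Holonomy changes the derivative of a transverse vector field by a multiple of its value, so $e\cdot p=O(hy)$. The curve $\{p=0\}$ is thus directed by $e+O(h)\xi$. By \eqref{eq:db}, the derivative of $\log|yb|$ along it is
\[\sqrt\kappa-\ps{m',e}+o(1)\geq\sqrt\kappa/2 .\]
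So there is a point where $p=0$ and $|yb|=1$. At this point, the value of the Killing form on $X$ bounds the second derivative of $y$. This gives the required bound.
\end{proof}

As before, there is an equivariant map to $\R P^1$, and $z$ commutes with $\Gamma$. So $z$ induces an element of $G$. Let us check (R2), assuming by contradiction that $\langle z\rangle\times\{\phi^s\}$ is not recurrent.

Fix an $N$-line above $\A$. At each of its points, the pairs $(\eta,h)$ with $\eta$ in the adapted class modulo $E$ form a hyperbolic plane. We identify these planes using $\phi^s$. The pull-back by $z^n$ of the field $(\eta,h)$ used above traces a curve $c_n(v)$. Its horizontal speed is $\sqrt\kappa-\ps{m,e}\geq\sqrt\kappa/2$, so $c_n$ is a graph over the whole real axis.

The points $c_n(0)$ and $c_{n+1}(0)$ are at distance at most some $C$. By non-recurrence, there is $n_0$ such that the curves $c_n$ and $c_{n'}$ are at distance more than $2C$ when $n'-n\geq n_0$. All these pairs are then in the same order. Replacing $z$ by $z^{-1}$ if needed, $c_{n'}$ lies below $c_n$. So the distance from $c_n$ to $c_0$ grows linearly, and $(c_n(0))_{n\geq n_0}$ is a quasi-geodesic ray below $c_0$. Its endpoint is not $\infty$. The powers of $z$ thus have a limit field different from $N$, a contradiction.

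\subsection{The case $\A=\emptyset$}\label{ss:flat}

We check (R1), assuming by contradiction that $\phi^s$ is not recurrent. By Proposition \ref{prop:ads4} with $\Y=M$, there is an open set $\X$ on which $\kappa=0$. Take a short transversal $\gamma$ in its generic part, and let $\U$ be the saturation of $\gamma$. The best constant $C_x$ in Lemma \ref{lem:nonlocal} is lower semi-continuous on $\U$. By Baire's theorem, we may choose $\gamma$ so that it is bounded near $\gamma$.

On $\U$ we have $w\perp\I$. So the fields $X_\tau$ lie in $\kk_0$, by Lie's theorem. On $\widetilde\U$, the Abelian ideals $\mathfrak v_\tau$ of all the leaves span a nilpotent algebra of complete Killing fields. Let $\mathbf A$ be the corresponding group. It contains $\phi^s$ and is normalized by $\Gamma'=\pi_1(\U)$. Its orbits are orthogonal to $w$, because the transverse derivative of $\theta(X)$ is $-2\ps{X,w}$. Hence $\xi$ is parallel along them.

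For close parameters $\tau\neq\tau'$, we have $\mathfrak v_\tau\cap\mathfrak v_{\tau'}=\R\xi$, since $\gamma$ has no conjugate points. Evaluating the bracket at $\gamma(\tau')$ gives
\begin{equation}\label{eq:heis}
[X_\tau,X_{\tau'}]=-\ps{X_\tau(\gamma(\tau')),e(\tau')}\,\xi .
\end{equation}
This is non-zero when $e(\tau)$ and $e(\tau')$ are close unit vectors.

\begin{lemma}\label{lem:returns}
For every $x$ on $\gamma$ there are $x_k\to x$, $\gamma_k\in\Gamma'$, $s_k\in\R$ and $\beta_k\in\I_{x_k}$ with $|\beta_k|\to\infty$, such that $\gamma_k\phi^{s_k}u_k$ is bounded in $\Isom(\widetilde\U)$. Here $u_k\in\mathbf A$ is the exponential of the field with jet $(0,\xi\wedge\beta_k)$ at $x_k$.
\end{lemma}

\begin{proof}
A small disk through $x$ transverse to $N$ sweeps out an infinite volume under $\phi^s$. So its projection to $M$ has arbitrarily large return times. We get isometries $a_k=\gamma_k\phi^{s_k}$ with $|s_k|\to\infty$, and points $x_k\to x$ with $a_kx_k\to x$. By non-recurrence, their differentials are unbounded. Replacing $a_k$ by its inverse, which has the same form, we assume $h'<2h$ at $x_k$. By Lemma \ref{lem:nonlocal}, we can choose $u_k$ so that $b(x_k)$ is bounded for $a_ku_k$. It remains to exclude that $h'(x_k)\to0$ along a subsequence.

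In that case $a_ku_k$ would map a transversal of fixed size onto an arbitrarily short one near $x$. So there would be $y_k\to x$ such that $a_ku_ky_k$ lies near $y_k$, in its plaque. Go from $\phi^{s_k}u_ky_k$ to $y_k$ inside their $\mathbf A$-orbit, and then to $a_ku_ky_k$ inside the plaque. This path projects to a leafwise loop of $\X$. Its holonomy on $N$ is comparable to $(h'/h)^{\pm1}$, contradicting Observation \ref{obs:holonomy}.
\end{proof}

By Auslander's theorem, $(\overline{\Gamma'\mathbf A})^0$ is solvable. Let $\mathbf S$ be its universal cover and $\Lambda\subset\mathbf S$ the preimage of $\Gamma'$. We also lift $\mathbf A$ to a connected subgroup of $\mathbf S$. Embed $\mathbf S$ as a closed linear group with unipotent nilradical (\cite{Ho}, XVIII.3), and let $\mathbf L$ be the real Zariski closure of $\Lambda$.

In Lemma \ref{lem:returns}, the $\gamma_k$ lie in finitely many cosets of $(\overline{\Gamma'\mathbf A})^0$. After extracting and multiplying by a fixed element of $\Gamma'$, we may assume that $\gamma_k\in\Lambda$ and that $\gamma_k\phi^{s_k}u_k$ is bounded in $\mathbf S$. The group $\mathbf L\mathbf A$ is closed, both factors being algebraic. So a bounded sequence of $\mathbf L\mathbf A$ is a product of bounded sequences of $\mathbf L$ and $\mathbf A$. Hence $\phi^{s_k}u_k$ belongs to the unipotent group $\mathbf L\cap\mathbf A$, up to a bounded factor in $\mathbf A$.

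Take logarithms, work modulo $\xi$ and divide by $|\beta_k|$. By \eqref{eq:heis}, the fields $X_\tau$ commute modulo $\xi$. More precisely, $[X,X_\tau]\in\R\xi$ for every $X$ in the Lie algebra of $\mathbf A$. To see this, write $X_\tau=\sigma\xi$ on its leaf, so that $[X,X_\tau]=(X\cdot\sigma)\xi$ there. The gradients of such functions $\sigma$ satisfy \eqref{eq:transport} and are orthogonal to $w$. Their scalar products therefore define a Euclidean structure on $\mathfrak v_\tau/\R\xi$, up to a factor which is constant along the $\mathbf A$-orbits. So $\mathrm{ad}\,X$ is skew-symmetric and nilpotent on this space, hence zero. The bounded factor thus disappears in the limit.

We obtain, for every $\tau$, a unit vector $e(\tau)\in\I$ such that $X_\tau\in\mathrm{Lie}(\mathbf L)+\R\xi$. Among these, there are close parameters $\tau\neq\tau'$ with $e(\tau)$ close to $e(\tau')$. By \eqref{eq:heis}, $\phi^s$ lies in $[\mathbf L,\mathbf L]$, hence in the Zariski closure of $[\Lambda,\Lambda]$. The latter group is discrete and unipotent, so it is cocompact in its Zariski closure (\cite{Ra}, Chapter II). Thus $\phi^s$ is bounded modulo $\Gamma'$, and is recurrent. This contradiction ends the proof of Theorem \ref{thm:topology}.

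\subsection{Proof of Corollary \ref{cor}}

Suppose that $\Isom(M,g)$ is not compact, and pass to the time-oriented cover. The normal subgroup given by Lemma \ref{lem:criterion} is finitely generated. Together with its conjugate, it would generate an infinite nilpotent normal subgroup of the original fundamental group, whose center contradicts the hypothesis. So, by Theorem \ref{thm:topology}, $\Gamma$ normalizes a non-trivial torus acting on $\tM$.

The orbits of this torus are compact and $\Gamma$ is torsion free, so $\Gamma$ permutes them freely. The quotient of $M$ by their images has dimension less than $n=\dim M$. Hence $M$ has an open cover of multiplicity at most $n$ by sets which lift to $\tM$. As $M$ is aspherical, its identity map factors up to homotopy through a complex of dimension less than $n$. This contradicts $H_n(M;\Z/2)\neq0$. \qed

\end{document}
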